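\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.8cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Lie}{\mathcal{L}}

\title{Non-uniqueness of the Ricci flow through conical singularities\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a four-dimensional cone which is the asymptotic cone of a complete gradient shrinking Ricci soliton, and also of two complete expanding Ricci solitons on smooth manifolds that are not homeomorphic. All three solitons have positive scalar curvature. Hence a smooth four-dimensional Ricci flow can form an isolated conical singularity after which neither its geometry nor its topology is determined.
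\end{abstract}

\section{Introduction}
A \textit{Ricci soliton} consists of a Riemannian metric $g$ and a vector field $X$ satisfying
\begin{equation}\label{RS}
 E(g,X):=\Ric(g)+\tfrac12\Lie_Xg-\lambda g=0
\end{equation}
for a constant $\lambda$. A \textit{shrinker} ($\lambda>0$) generates a Ricci flow for $t<0$, and an \textit{expander} ($\lambda<0$) generates one for $t>0$. If a shrinker and an expander have the same asymptotic cone, their flows join to give a Ricci flow which passes through a singularity at $t=0$, as in the examples of Feldman, Ilmanen and Knopf \cite{FIK}.

A basic question is whether the flow before a singularity determines the flow after it. Bamler and Kleiner \cite{BK} showed that it does in dimension three. Angenent and Knopf \cite{AK} showed that it does not in dimensions five and above, by finding shrinkers with several continuations by expanders. To our knowledge, dimension four has remained open. The solitons of \cite{AK} are doubly warped products, and in dimension four shrinkers of this kind appear to be scarce. Buttsworth \cite{But} proved compactness of the $SO(2)\times SO(3)$-invariant shrinkers on $\Sp^4$, and Deng and Wang \cite{DW} have confirmed his conjecture that they are all round. In this paper we use solitons with far less symmetry to show that uniqueness fails in dimension four.

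For even $n$, let $\Gamma_n$ be the group of unit quaternions generated by $e^{2\pi i/n}$ and $j$, acting on $\R^4$ from the left. Write $z$ for the position vector and $g_e$ for the Euclidean metric. Let $g_C$ be a metric on $(\R^4\setminus 0)/\Gamma_n$ whose components are homogeneous of degree zero. We call a soliton \textit{asymptotic to} $g_C$ if the complement of a compact set can be identified with $\{|z|>R\}/\Gamma_n$ so that, for all $l\ge0$,
\begin{equation}\label{AC}
 \partial^l(g-g_C)=O(|z|^{-2-l}),\qquad \partial^l(X-\lambda z)=O(|z|^{-1-l}).
\end{equation}

\begin{thm}\label{main}
For every sufficiently large even $n$, there is a Riemannian cone $g_C$ over $\Sp^3/\Gamma_n$ and there are three complete Ricci solitons of positive scalar curvature, on smooth connected four-manifolds, which are asymptotic to $g_C$:
\begin{itemize}
\item a gradient shrinker $M_0$;
\item an expander $M_1$ with Euler characteristic $\frac n2+1$;
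\item an expander $M_2$ which is diffeomorphic to a plane bundle over $\mathbb{RP}^2$.
\end{itemize}
\end{thm}

\begin{thm}\label{flow}
There is a complete four-dimensional Ricci flow, defined for $t<0$, which forms an isolated conical singularity at $t=0$ and has two continuations to $t>0$ by complete smooth Ricci flows on non-homeomorphic manifolds. All three flows have positive scalar curvature and satisfy $|\Rm|\le C/|t|$. As $t\to0$, each converges to the same cone in the pointed Gromov--Hausdorff sense, and smoothly away from the vertex.
\end{thm}

Thus uniqueness is not restored by excluding orbifolds, or by requiring that lower scalar curvature bounds be preserved. Both conditions are natural in view of the programme of Bamler and Chen \cite{BC} for continuing four-dimensional flows by expanders.

The idea of the proof is as follows. Take a Gibbons--Hawking metric \cite{GH} with many nuts placed around a circle. It is nearly a soliton, but there is an obstruction of the kind found by Biquard \cite{Biq} and by Deruelle and Ozuch \cite{DO}: the vector field pushes the nuts outward when $\lambda>0$ and inward when $\lambda<0$. We cancel this force by placing a small Ricci-flat instanton at the centre. The Schwarzschild metric attracts the nuts, and gives $M_0$. The double cover of the Atiyah--Hitchin manifold, with its orientation reversed, repels them, and gives $M_1$. The expander $M_2$ is a perturbation of a quotient of one from \cite{FIK}.

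The insertion of such instantons into collapsed Gibbons--Hawking metrics is due to Foscolo \cite{Fos}. In his hyperk\"ahler setting the orientations agree and no forces arise. Other recent constructions include positive Einstein four-manifolds with large Betti numbers \cite{Oz,BL,CS}, a compact non-K\"ahler shrinker in dimension eight \cite{BW}, and a non-K\"ahler expander with a K\"ahler cone \cite{BCC}.

\section{Preliminaries}
Throughout, $k=n-2$ is a large even number. We write $A\lesssim B$ if $A\le C(\log k)^CB$ with $C$ independent of $k$. Constants in $O(\cdot)$ contain no logarithms. We fix a H\"older exponent $\alpha\in(0,1)$.

\subsection{The soliton equation}
Given a background $(g_0,X_0)$, put $\mathcal Bh=\dv h-\frac12\nabla\tr h$ and $L=\Delta+2\Rm$. The DeTurck trick gives
\begin{gather}
 E(g_0+h,X_0-\mathcal Bh)=E(g_0,X_0)+Ph+Q(h),\label{expand}\\
 Ph=-\tfrac12Lh+\tfrac12(\Ric\circ h+h\circ\Ric)+\tfrac12\Lie_{X_0}h-\lambda h,\qquad Q(h)=R_2-\tfrac12\Lie_{\mathcal Bh}h,\nonumber
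\end{gather}
where $R_2=\Ric(g_0+h)-\Ric(g_0)-D\Ric(h)$. Any zero of \eqref{expand} is a soliton, so we never need to show that $\mathcal Bh=0$. On a gradient soliton with $X_0=\nabla f$ we have $P=-\frac12L_f$, where $L_f=L-\nabla_{\nabla f}$.

\begin{lem}\label{flat}
Let $\lambda\ne0$ and $\beta\in(0,2)$. Let $S$ be bounded by $|z|^{-2}(1+|z|^{-\beta})$ in the scale-invariant $C^\alpha$ norm on $\R^4\setminus0$. If $\lambda>0$, assume that $\int Se^{-\lambda|z|^2/2}=0$. Then $\Delta h-\lambda z\cdot\nabla h=S$ has a solution bounded by $C(1+|z|^{-\beta})$ in the scale-invariant $C^{2,\alpha}$ norm. It is linear in $S$ and independent of $\beta$. If $\lambda<0$, it is $O(|z|^{-2})$ at infinity.
\end{lem}
\begin{proof}
Subtracting a cut-off Newtonian potential removes the singularity at the origin. For $\lambda<0$, use the barrier $(1+|z|^2)^{-1}$. For $\lambda>0$, take the solution of Gaussian mean zero given by the spectral gap of the Ornstein--Uhlenbeck operator, and use the barrier $1-|z|^{-2}$ for large $|z|$. Finally, $h(z/\sqrt{-2\lambda t})$ solves an inhomogeneous heat equation. Its Schauder estimates in the space variables give the H\"older bound at infinity.
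\end{proof}

\begin{rmk}\label{reg}
\normalfont The same substitution turns the vanishing of \eqref{expand} on a nearly Euclidean end into a strongly parabolic system on an annulus, with $|z|\to\infty$ corresponding to $t\to0$. Suppose $h$ solves it and has small scale-invariant $C^{2,\alpha}$ norm $\delta$. Suppose also that the background differs from $(g_e,\lambda z)$ by a relative error $O(\delta|z|^{-4})$, with all derivatives. For $\lambda>0$, interior estimates show that $h$ has a smooth homogeneous limit $\gamma$, that $\partial^l\gamma=O(\delta|z|^{-l})$, and that \eqref{AC} holds with $g_C=g_e+\gamma$. For $\lambda<0$, if $h$ tends to such a $\gamma$, estimates up to the initial time give \eqref{AC} and $\partial^lh=O(\delta|z|^{-l})$.
\end{rmk}

\subsection{A ring of nuts}
Let $P_1=\{p_1,\dots,p_k\}$ be equally spaced points on the unit circle in $\{x_3=0\}\subset\R^3$. Let $p_{k+1}=-p_{k+2}=(0,0,b)$. We treat two cases together:
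\[
 \textit{shrinking case:}\ \ b\in[\tfrac12,2],\ m=1;\qquad\qquad \textit{expanding case:}\ \ b=0,\ m=-4 .
\]
In the shrinking case, $P_2=\{p_{k+1},p_{k+2}\}$ is the set of \textit{poles}. In the expanding case, every object associated with $P_2$ is to be omitted. Set $W_j=\frac1{2k|x-p_j|}$ and $W=\sum_{j=1}^nW_j$. The Gibbons--Hawking metric is
\[
 \bar g=W\,dx^2+k^{-2}W^{-1}\eta^2,\qquad d\eta=k*dW,
\]
where $\eta$ is a connection on a circle bundle of period $2\pi$. It is hyperk\"ahler, with parallel forms $\omega_1,\omega_2,\omega_3$, and it closes up smoothly at the \textit{nuts} $p_j$, except for a $\mathbb Z_2$ orbifold point at the origin when $b=0$. Let $e_0$ be the unit vector along the circles. Volume is normalised to be $W\,d^3x$ on invariant functions, and $\|\cdot\|_2$, $\langle\cdot,\cdot\rangle$ refer to this measure. The function $u=\frac2k\sum_j|x-p_j|$ is smooth and satisfies $\Delta u=8$. The end is that of $\R^4/\mathbb Z_n$, with $|z|^2=2n|x|/k$, and there $\bar g=g_e+O(|z|^{-4})$ and $u=|z|^2+O(|z|^{-2})$.

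The dihedral group $D_k\subset SO(3)$ of the ring and the map $x\mapsto-x$ lift to isometries. The latter lifts to an involution $\sigma$ which reverses the circles and acts as $j$ at infinity. In the shrinking case, \textit{invariant} means invariant under all of these lifts, including the circle action. In the expanding case, radial gauge identifies the bundle near the origin with the Hopf bundle of degree two, on which $SO(3)$ acts and commutes with $\sigma$. \textit{Invariant} then refers to the resulting group $D_k\times\langle\sigma\rangle$.

Let $d$ be the Euclidean distance to $\{p_1,\dots,p_n\}$. Put $\rho=k^{-1}+\min\{d,|x|\}$ for $|x|\le4$, and $\rho=|x|^{1/2}$ otherwise. We have $\frac1{2k}\le dW\le1$ and $|\partial^lW|\le C_ld^{-l}W$, and $1\lesssim W\lesssim1+\frac1{kd}$ on $\{|x|\le10\}$. So, after locally unwrapping the circle away from the nuts, $\bar g$ has bounded geometry at scale $\rho$, up to powers of $\log k$. All H\"older norms and elliptic estimates are taken at this scale on these local covers.

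We will use the Hardy inequalities
\begin{equation}\label{hardy}
 \int_{\R^3}d^{-2}v^2\,d^3x\lesssim\int_{\R^3}|\partial v|^2d^3x,\qquad \|\rho^{-1}h\|_2\lesssim\|\nabla h\|_2 .
\end{equation}
The first combines the three-dimensional Hardy inequality near each $p_j$ with the logarithmic two-dimensional one transverse to the ring. It remains true with the origin added to the $p_j$. The second follows by applying it to the $L^2$ norm of a tensor $h$ on the circles.

Forms of the duality opposite to the $\omega_i$ can be written $F=\sum v_l(k^{-1}\eta\wedge dx_l+W*dx_l)$. If $v=v(x)$, then
\begin{equation}\label{energy}
 \|dF\|_2^2=\int_{\R^3}|\curl v|^2+|W^{-2}\dv(W^2v)|^2\,d^3x,\qquad W^{-2}\dv(W^2\partial\psi)=W^{-1}\Delta_x(W\psi).
\end{equation}
Define $\R^3$-valued harmonic functions $\varphi_i=\sum_{p_j\in P_i}p_jW_j$. By \eqref{energy}, the gradients of the three components of $\varphi_i/W$ give closed forms $F_1,F_2,F_3$. Let $h_i$ be the multiple of $\sum_l\omega_l\circ F_l$ with $h_i(e_0,e_0)=-2\dv(\varphi_i/W)$. This tensor is invariant, trace-free and divergence-free, and $Lh_i=0$. Computing in the orthonormal frame, and using $\varphi_1+\varphi_2=xW-\frac14\partial u$, we get $|h_i|^2=16|\partial(\varphi_i/W)|^2$ and
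\begin{equation}\label{hess}
 \nabla^2u-2\bar g=h_1+h_2,\qquad \langle h_i,h_l\rangle=16\pi\kappa_ib_i^2\delta_{il}.
\end{equation}
Here $\kappa_i=|P_i|/k$, $b_1=1$ and $b_2=b$. The second formula follows by integrating $2W\partial\psi\cdot\partial\psi'=\Delta_x(W\psi\psi')$, which holds wherever $W\psi$ and $W\psi'$ are harmonic.

To estimate the $h_i$, let $\varphi=A_1\varphi_1+A_2\varphi_2$. Choose an equivariant, compactly supported $\xi:\R^3\to\R^3$ with $\xi(p)=A_ip$ on $P_i$ and $|\partial\xi|\le C|A|$. If $|x|\le10$ and $p_j$ is the nearest nut, then
\begin{equation}\label{Z}
 \frac\varphi W=\xi+\frac ZW,\qquad Z=\sum_l(\xi(p_l)-\xi)W_l,\qquad |\partial Z|+d^{-1}|Z-Z_j|\lesssim|A|W,
\end{equation}
where $Z_j=\sum_{p_l\ne p_j}(\xi(p_l)-\xi(p_j))W_l(p_j)$. This sum vanishes if $p_j=0$, and otherwise
\begin{equation}\label{Zj}
 Z_j=-\frac{A_1p_j}{\pi}+O\Big(\frac{|A|}k\Big)\ \text{ on }P_1,\qquad Z_j=-\frac{A_2p_j}{2\sqrt{1+b^2}}+O\Big(\frac{|A|}k\Big)\ \text{ on }P_2 .
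\end{equation}
Also, $\varphi_1$ vanishes on the $x_3$-axis and $\varphi_2$ vanishes on the plane $x_3=0$. It follows that $|h_i|\gtrsim k$ at $P_i$, and
\begin{equation}\label{hbounds}
 |h_1|\lesssim\rho^{-1}\text{ near }P_1,\qquad |h_2|\lesssim k^{-1}\rho^{-2}\text{ near }P_2,\qquad |h_i|\lesssim\kappa_i(1+\rho)^{-4}\text{ elsewhere}.
\end{equation}
Let $T_i=k\zeta_ih_i$, where $\zeta_i$ is a standard cut-off supported within Euclidean distance $k^{-1}$ of $P_i$. Then
\begin{equation}\label{gram}
\begin{gathered}
 \|\nabla h_1\|_2\lesssim k,\quad \|\nabla h_2\|_2\lesssim k^{1/2},\quad \|\rho T_1\|_2\lesssim1,\quad \|\rho T_2\|_2\lesssim k^{-1/2},\\
 \langle T_1,h_1\rangle\gtrsim k,\quad \langle T_2,h_2\rangle\gtrsim1,\quad |\langle T_1,h_2\rangle|+|\langle T_2,h_1\rangle|\lesssim k^{-1}.
\end{gathered}
\end{equation}

\subsection{The instantons}
In the shrinking case, let $I$ be the Riemannian Schwarzschild metric on $\R^2\times\Sp^2$. Here $\sigma$ acts freely, as a reflection times the antipodal map. In the expanding case, let $I$ be the double cover of the Atiyah--Hitchin manifold. This is a complete hyperk\"ahler plane bundle over $\Sp^2$, with an isometric $SO(3)$ action which rotates the parallel forms \cite{AH}. After scaling, the metric of $I$ near infinity is, equivariantly,
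\begin{equation}\label{ALF}
 V_I\,dx^2+V_I^{-1}\eta_I^2+O(|x|^{-2}),\qquad V_I=1+\frac{\nu+m}{2|x|},\qquad d\eta_I=*d\frac\nu{2|x|}.
\end{equation}
For Schwarzschild, $\nu=0$ and $x$ is the isotropic coordinate. In the expanding case, $\nu=2$ and the end is the quotient of \eqref{ALF} by $\sigma$ (see \cite{AH,Fos}). We have chosen the sign of $\eta_I$ opposite to the hyperk\"ahler one. In both cases, $\nu$ is the number of $p_j$ at the origin.

The following lemma is proved in the Appendix.

\begin{lem}\label{model}
Let $a\in(0,1)$, and consider $L:C^{2,\alpha}_{-a}\to C^\alpha_{-a-2}$ on invariant tensors, where the subscript is the growth rate. On $I$, on $\R^3\times\Sp^1$, and on Taub--NUT with $D_k$ symmetry, this map has an inverse bounded independently of $k$. On Taub--NUT with only the cyclic symmetry about an axis, it is Fredholm with one-dimensional kernel.
\end{lem}

\section{The shrinker and the first expander}
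This section proves the following theorem, assuming two propositions that are established in Sections \ref{linear} and \ref{forces}.

\begin{thm}\label{two}
For large even $k$, there is a complete shrinker $M_0$ asymptotic to a metric $g_C=g_e+\gamma$, where $\gamma$ is circle-invariant and $|\partial^l\gamma|\lesssim k^{-7/4}|z|^{-l}$ for each $l$. There is also a complete expander $M_1$ asymptotic to $g_C$, with Euler characteristic $\frac k2+2$.
\end{thm}

Let $\lambda=\tau/k$ with $|\tau-m|\le\frac12$. Fix a small $r_0>0$, independent of $k$, and a radial cut-off $\chi$ equal to $1$ for $|x|\le r_0$ and to $0$ for $|x|\ge2r_0$. On $\{|x|\ge2k^{-1/2}\}$, put
\[
 g_0=V\,dx^2+k^{-2}V^{-1}\eta^2,\qquad V=W+\frac{m\chi}{2k|x|},\qquad X_0=\frac\lambda2(1-\chi)\nabla^{\bar g} u .
\]
Near the origin, $W=W_0+\frac\nu{2k|x|}+O(|x|^2)$ with $W_0=\frac12+O(k^{-1})$. So, where $|x|\approx k^{-1/2}$, the metric $g_0$ agrees up to $O(k^{-1})$ with $(k^2W_0)^{-1}$ times \eqref{ALF}, written in the variable $kW_0x$. We interpolate there and fill in with $I$. In the expanding case we first divide the outer region by $\sigma$, but we continue to compute on its double cover. In both cases the result is a smooth manifold.

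Let $E_0=E(g_0,X_0)$. By \eqref{hess} and the Ricci formula for circle bundles,
\begin{equation}\label{E0}
 E_0=\begin{cases}\frac\lambda2(h_1+h_2),&|x|\ge2r_0,\\[2pt]
 \frac{\Delta_xV}{2V^2}(2e_0\otimes e_0-g_0)+O(k^{-1}|x|^{-1}+k^{-2}|x|^{-4}),&2k^{-1/2}\le|x|\le2r_0.\end{cases}
\end{equation}
Indeed, the remaining Ricci terms are bounded by $C|\partial(V-W)|(|\partial V|+|\partial W|)$. Further in, $E_0=O(k^{-1}\rho^{-2})$, where $\rho\approx k^{-1}$ on the core of $I$.

Set $a=\frac1{100}$ and $\beta=\frac32$. Let $w=\rho^{-a}$ within distance $\frac1{10}$ of the origin or a pole, $w=\min\{\rho,k^{1/2}\}^{-\beta}$ for $|x|\ge4$, and $w=1$ elsewhere. For a source $S$, let $\|S\|$ be the supremum of $\rho^2w^{-1}$ times its local scale-invariant $C^\alpha$ norm. For a perturbation $h$, let $\|h\|_*$ be the supremum of $w^{-1}$ times its local scale-invariant $C^{2,\alpha}$ norm, plus $\|k^{-1}z\cdot\nabla h\|$ taken over $\{|x|\ge4\}$. Then
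\begin{equation}\label{small}
 \|E_0\|\lesssim k^{-1},\qquad \|Q(h)-Q(h')\|\lesssim k^a(\|h\|_*+\|h'\|_*)\|h-h'\|_*
\end{equation}
whenever $\|h\|_*,\|h'\|_*\le k^{-1/2}$. In the shrinking case, we also set $Y_0=\lambda\zeta(k^{-1/2}|z|)z$ and $T_0=\frac12\Lie_{Y_0}g_0$, where $\zeta\ge0$ is a bump function on $[1,2]$. In the expanding case, $Y_0$ and $T_0$ are omitted.

\begin{prop}\label{inverse}
There is a linear map $S\mapsto(h,c_0,c_1,c_2)$ on invariant tensors with
\[
 Ph+c_0T_0-c_1T_1-c_2T_2=S,\qquad \|h\|_*+\sum\|c_iT_i\|\lesssim\|S\| .
\]
In the expanding case, $h=O(|z|^{-2})$ at infinity.
\end{prop}

By \eqref{small} and the contraction principle, there are $h$ and $c_i$ with $\|h\|_*+\sum\|c_iT_i\|\lesssim k^{-1}$ and
\begin{equation}\label{modulo}
 E(g,X)=c_1T_1+c_2T_2,\qquad g=g_0+h,\qquad X=X_0-\mathcal Bh+c_0Y_0 .
\end{equation}
The extra quadratic term $\frac12c_0\Lie_{Y_0}h$ obeys the same bound as $Q$, and we include it in $Q$.

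In the expanding case we can also prescribe the cone. Let $\gamma$ be invariant and homogeneous, of size $\lesssim k^{-7/4}$, and let $\chi_\infty$ be a cut-off to $\{|z|\ge k^{1/2}\}$. Then $\|\chi_\infty\gamma\|_*\lesssim k^{-1}$, so we may solve \eqref{modulo} with $h-\chi_\infty\gamma$ in the range of Proposition \ref{inverse}.

We identify the manifolds for different $b$ equivariantly. The operators then vary continuously with $(\tau,b)$. Using a partition of unity in these parameters, we may take the right inverse, and hence the solution, to be continuous too.

\begin{prop}\label{force}
As $k\to\infty$, these solutions satisfy, for $i=1,2$,
\[
 \langle c_1T_1+c_2T_2,h_i\rangle=\frac{8\pi\kappa_i}k\Big(\tau b_i^2-\frac m{b_i}+O(r_0)+o(1)\Big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{two}]
In the shrinking case, $\tau-1$ has opposite signs on the sides $\tau=\frac12,\frac32$ of the parameter rectangle, and $\tau b^2-b^{-1}$ has opposite signs on the sides $b=\frac12,2$. Take $r_0$ small and $k$ large. The Poincar\'e--Miranda theorem gives parameters at which both pairings in Proposition \ref{force} vanish. By \eqref{gram}, $c_1=c_2=0$ there. So $(g,X)$ is a complete shrinker, and it is smooth by elliptic regularity. Let $M_0$ be its quotient by the free involution $\sigma$. Where $|z|\ge k^{1/2}$, the tensor $h$ has size $\lesssim k^{-1}k^{-\beta/2}=k^{-7/4}$. After rescaling, Remark \ref{reg} provides $\gamma$.

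This $\gamma$ is invariant under every lift of $D_k\times\{\pm1\}$, and the two cases have the same end. We may therefore prescribe $\gamma$ in the expanding case. The intermediate value theorem gives $\tau\in(-\frac92,-\frac72)$ with $c_1=0$. The resulting expander $M_1$ is asymptotic to $g_C$ by Remark \ref{reg}. It is the union of $I$, of balls around $\frac k2$ nuts, and of a circle bundle, which gives its Euler characteristic.
\end{proof}

\section{Inverting the linearisation}\label{linear}
The main difficulty in Proposition \ref{inverse} is that the ring degenerates as $k\to\infty$. We handle it with an energy estimate that loses only logarithms. In the next two lemmas the metric is $\bar g$, and $q(h)=-\langle Lh,h\rangle$.

\begin{lem}\label{coercive}
If $h$ is invariant and compactly supported, and $\langle h,T_i\rangle=0$ for $i=1,2$, then $\|\nabla h\|_2^2\lesssim q(h)$.
\end{lem}
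\begin{proof}
Write $h=\phi\bar g+\sum\omega_l\circ F_l$. As on any hyperk\"ahler four-manifold, $q(h)$ is a positive combination of $\|\nabla\phi\|_2^2$ and the $\|dF_l\|_2^2$. Also $\|\nabla h\|_2^2\le q(h)+C\int|\Rm|\sum|F_l|^2$, where $|\Rm|\lesssim\min\{\rho^{-2},W^{-1}d^{-2}\}$. So we need weighted $L^2$ bounds for the $F_l$. We may treat the circle average and its complement separately.

\textbf{Step One: forms of mean zero on the circles.}
Let $K$ generate the circle action, and put $\theta=k(1+|x|^2)^{-1/4}$. Then $|K|\lesssim\theta^{-1}$, $|\nabla K|\lesssim(\theta\rho)^{-1}$, $|\nabla\theta|\lesssim\theta^2/k$ and $\rho^{-1}\lesssim\theta$. For a one-form $\varsigma$ of mean zero, Wirtinger's inequality and \eqref{hardy} give
\[
 \|\theta\varsigma\|_2\le\|\theta\Lie_K\varsigma\|_2\lesssim\|\nabla\varsigma\|_2 .
\]
Given $F$ of mean zero, solve $\nabla^*\nabla\varsigma=d^*(\theta F)$ with finite energy. Then $d^*\varsigma=0$, and $\theta F-2d^-\varsigma$ is an $L^2$ harmonic form, where $d^-$ is the part of $d$ with the duality of $F$. Hitchin \cite{Hit} showed that $L^2$ harmonic forms on a complete manifold are invariant under Killing fields of linear growth. His proof is an integration by parts, and allows orbifold points. Our form has mean zero, so it vanishes. Thus
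\[
 \|\theta F\|_2^2=2\|\nabla\varsigma\|_2^2=2\langle d^*(\theta F),\varsigma\rangle\lesssim\|\theta^{-1}d^*(\theta F)\|_2\|\nabla\varsigma\|_2 .
\]
Hence $\|\theta F\|_2\lesssim\|dF\|_2+k^{-1}\|\theta F\|_2$, and so $\|\rho^{-1}F\|_2\lesssim\|dF\|_2$.

\textbf{Step Two: circle-invariant forms.}
In this step $|\cdot|_2$ is the norm of $L^2(\R^3)$, and we normalise $q(h)\le1$. The three forms $F_l$ correspond to a triple $v$ of vector fields. Write $v=v'+\partial\psi$, where $\dv v'=0$ and $\psi:\R^3\to\R^3$ is decaying and $D_k$-equivariant. By \eqref{hardy} and \eqref{energy}, $|v'/d|_2\lesssim|\curl v|_2\lesssim1$. Since $|\partial\log W|\le1/d$, the function $s=W^{-1}\Delta_x(W\psi)$, defined away from the nuts, has $|s|_2\lesssim1$.

Let $\Psi_1$ and $\Psi_2$ be the Newtonian potentials of $Ws$ restricted to $\{d\ge k^{-1}\}$ and $\{d<k^{-1}\}$. On the first set $W\lesssim\min\{1,d^{-1}\}$, and on the second $W\lesssim(kd)^{-1}$. By \eqref{hardy},
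\[
 |\partial\Psi_1|_2+|\partial^2\Psi_1|_2+\sup|\Psi_1|\lesssim1,\qquad |\partial\Psi_2|_2\lesssim k^{-1}.
\]
The function $W\psi-\Psi_1-\Psi_2$ is harmonic away from the nuts and decays, so it equals $\sum\psi(p_j)W_j$. By equivariance, it is a combination of $\varphi_1$ and $\varphi_2$. Subtracting a combination of the $h_i$ from $h$ changes this combination arbitrarily. So we may assume that $\psi=(\Psi_1+\Psi_2+\varphi)/W$, with $\varphi$ as in \eqref{Z} and with $A$ of our choosing. By \eqref{Zj} and equivariance, we can choose $|A|\lesssim1$ so that $\Psi_1(p_j)+Z_j=0$ for every $j$.

We claim that $|\partial\psi/d|_2\lesssim1$. For any $\Psi$ we have $|\partial(\Psi/W)|\le W^{-1}(|\partial\Psi|+|\Psi|/d)$. Together with $dW\ge\frac1{2k}$ and \eqref{hardy}, this controls the contribution of $\Psi_2$. On $\{|x|\ge10\}$, where $dW\ge\frac14$, it controls $\Psi_1+\varphi$ as well. On $\{|x|\le10\}$, if $p_j$ is the nearest nut, \eqref{Z} gives
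\[
 d^{-1}\Big|\partial\frac{\Psi_1+\varphi}W\Big|\lesssim\frac{1+|\partial\Psi_1|}d+\frac{|\Psi_1-\Psi_1(p_j)|}{d^2}.
\]
The set of points nearest to $p_j$ is convex. Hardy's inequality on rays from $p_j$ therefore bounds the $L^2$ norm of the last term by $2|\partial\Psi_1/d|_2\lesssim|\partial^2\Psi_1|_2$. This proves the claim.

\textbf{Step Three: the kernel.}
We have shown that $h=h'+B_1h_1+B_2h_2$ with $\|\nabla h'\|_2^2\lesssim q(h)$. Pairing with $T_1,T_2$ and using \eqref{hardy} and \eqref{gram} gives $k|B_1|+k^{1/2}|B_2|\lesssim\|\nabla h'\|_2$. The lemma follows from \eqref{gram}.
\end{proof}

In the next lemma the weight at infinity is $\rho^{-\beta}$, and the term $z\cdot\nabla h$ is omitted from $\|h\|_*$. We allow any $\beta\in(1,2)$, and independent exponents $a\in(0,\frac12)$ at the origin and at the poles.

\begin{lem}\label{GHinv}
For invariant $S$, there is a unique decaying invariant solution of $Lh=S+c_1T_1+c_2T_2$ with $\langle h,T_i\rangle=0$. It satisfies $\|h\|_*+\sum\|c_iT_i\|\lesssim\|S\|$.
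\end{lem}
\begin{proof}
Let $\|S\|=1$, so that $\|\rho S\|_2\lesssim1$. Lemma \ref{coercive} and the Lax--Milgram theorem give the solution, with $\|\rho^{-1}h\|_2\lesssim1$. Pairing the equation with the $h_i$ and using \eqref{hbounds} and \eqref{gram} gives $|c_1|\lesssim1$ and $|c_2|\lesssim k^a$. This says that $\|c_iT_i\|\lesssim1$.

Near the ring, the $D_k$-orbit of a ball of radius $\rho$ has volume $\gtrsim\rho^2$. By invariance, the mean of $|h|^2$ on the ball is $\lesssim\|\rho^{-1}h\|_2^2$. Schauder estimates now bound $h$ on the set where $|x|\le2/\epsilon$ and the distance to the origin and the poles is at least $\epsilon/2$, for any fixed $\epsilon>0$.

Within $\epsilon$ of the origin or a pole, a rescaling of $\bar g$ is $O(\epsilon)$-close to $\R^3\times\Sp^1$, to Taub--NUT, or to its $\mathbb Z_2$ quotient. We fix $\epsilon$ small and apply Lemma \ref{model} to a cut-off of $h$. At a pole, the rescaled $h_2$ converges to a generator of the kernel, so the condition $\langle h,T_2\rangle=0$ removes that kernel. On $\{|x|\ge1/\epsilon\}$ we argue in the same way, using that the Euclidean Laplacian is invertible for the weight $|z|^{-\beta}$.
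\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
Split $S$ into three parts with cut-offs at $|x|\approx k^{-1/2}$ and $\rho\approx k^{1/4}$. We solve for the inner part on $I$ by Lemma \ref{model}, and for the middle part on $\bar g$ by Lemma \ref{GHinv}. For the outer part we rescale lengths by $k^{-1/2}$ and use Lemma \ref{flat}.

In the shrinking case, the Gaussian mean of the outer part is an invariant constant tensor, and hence a multiple of $g_e$. We remove it by choosing $c_0$. This is possible because
\[
 \int\dv Y_0\,e^{-\lambda|z|^2/2}=\lambda\int\langle Y_0,z\rangle e^{-\lambda|z|^2/2}>0 .
\]

Now cut off the inner solution at $|x|\approx k^{-3/8}$, the middle one at $|x|\approx k^{-5/8}$ and $\rho\approx k^{3/8}$, and the outer one at $\rho\approx k^{1/8}$, and add them. On each support, $P$ differs from the model operator by $\lesssim k^{-1/4}$ in operator norm.

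It remains to bound the commutators. Each cut-off is separated from the support of the corresponding source by a factor $k^{1/8}$ in scale. The model solutions do not depend on the weights, so we may also estimate them with other exponents. We use $\frac32a$ for the inner solution, $\frac12a$ at the origin and $\beta=\frac74$ for the middle one, and $\beta=\frac54$ for the outer one. This bounds the commutators by $\lesssim k^{-a/16}\|S\|$. A Neumann series now gives an exact right inverse.
\end{proof}

\section{The forces on the nuts}\label{forces}
A direct estimate of the quadratic terms in Proposition \ref{force} gives an error as large as the main term. We overcome this with the Bianchi identity.

\begin{proof}[Proof of Proposition \ref{force}]
Let $H_i$ be $h_i$ cut off at $|x|\approx k^{-1/4}$, so that it vanishes near the origin. We pair $H_i$ with the equation $E_0+Ph+c_0T_0+Q=c_1T_1+c_2T_2$. A term is called \textit{negligible} if it is $\lesssim\kappa_ik^{-6/5}$.

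\textbf{Step One: the main term.}
By \eqref{hess} and \eqref{E0}, the region $|x|\ge2r_0$ contributes $8\pi\lambda\kappa_ib_i^2+O(\kappa_ir_0/k)$. The function $\Delta_xV$ is supported in $\{r_0\le|x|\le2r_0\}$, and its integral is $2\pi m/k$. On this annulus,
\[
 W=\tfrac12+O(r_0),\qquad h_i(e_0,e_0)=-4\dv\varphi_i(0)+O(\kappa_ir_0)=-\frac{2\kappa_i}{b_i}+O(\kappa_ir_0).
\]
As $h_i$ is trace-free, the term containing $\Delta_xV$ contributes
\[
 \int\frac{\Delta_xV}{V^2}h_i(e_0,e_0)\,W\,d^3x=-\frac{8\pi m\kappa_i}{kb_i}+O\Big(\frac{\kappa_ir_0}k\Big).
\]
The remainder in \eqref{E0} contributes $O(\kappa_ir_0/k)$. So $\langle E_0,H_i\rangle$ has the asserted value.

\textbf{Step Two: the linear terms.}
We have $\langle T_0,H_i\rangle=0$, because $h_i$ is divergence-free. Next, $\langle\bar Lh,H_i\rangle=\langle h,\bar LH_i\rangle$, where $\bar L$ is the operator of $\bar g$. This involves only the cut-off region, and is $\lesssim\kappa_ik^{-1-(1-a)/4}$. The relative difference between $g_0$ and $\bar g$ is $O(\frac1{k|x|})$, and it contributes $\lesssim\kappa_ik^{-2+a}$. The term $\frac12\Lie_{X_0}h-\lambda h$ is $\lesssim k^{-2}w\rho^{-1}$ for $|x|\le4$, and is $\lesssim k^{-1}w\min\{k^{-1},\rho^{-2}\}$ further out. By \eqref{hbounds}, it also contributes $\lesssim\kappa_ik^{-2+a}$. All of these terms are negligible.

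\textbf{Step Three: a first estimate of the quadratic terms.}
We have $|Q|\lesssim k^{-2}w^2\rho^{-2}$. By \eqref{hbounds}, $|\langle Q,H_1\rangle|\lesssim k^{-1}$ and $|\langle Q,H_2\rangle|\lesssim k^{-2+2a}$. With \eqref{gram}, this shows that $|c_iT_i|\lesssim k^{-2+2a}\rho^{-2}$.

Let $\chi_1$ be a cut-off to the $\frac1{20}$-neighbourhood of the ring, and $\chi_2$ a cut-off to the $k^{-1/2}$-neighbourhood of the poles. The same bounds show that $\langle Q,(1-\chi_i)H_i\rangle$ is negligible. It remains to treat $\langle Q,\chi_ih_i\rangle$.

\textbf{Step Four: the Ricci curvature near the nuts.}
Let $U$ be the $\frac1{10}$-neighbourhood of the ring or of the poles, where $g_0=\bar g$. Put $Y=-\mathcal Bh$. On $U$, the operator $\mathcal B$ annihilates $D\Ric(h)$ and $E_0$. Applying it to \eqref{modulo} gives
\[
 \Delta Y=2\mathcal BS',\qquad S'=c_1T_1+c_2T_2-Q-\tfrac12\Lie_{X_0}h+\lambda h .
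\]
Here $S'$ is $\lesssim k^{-2+2a}\rho^{-2}$ in the local $C^\alpha$ norm. Let $Y'$ solve the same equation with zero boundary values. Then $\|\nabla Y'\|_2\le C\|S'\|_{L^2(U)}$. This is $\lesssim k^{-1+2a}$ for the ring and $\lesssim k^{-3/2+2a}$ for the poles.

By \eqref{hardy} and local estimates, as in Lemma \ref{GHinv}, we get $|Y'|+\rho|\nabla Y'|\lesssim k^{-1+2a}$ in both cases. (At a pole, passing from $\|\rho^{-1}Y'\|_2$ to a pointwise bound costs $\rho^{-1/2}\le k^{1/2}$.) The field $Y-Y'$ is harmonic, so it is $\lesssim k^{-1}$ by the maximum principle. Using \eqref{modulo} again, we obtain
\begin{equation}\label{better}
 |Y|+\rho|\nabla Y|+\rho|\Ric(g)|\lesssim k^{-1+2a}\quad\text{on the support of }\chi_i .
\end{equation}

\textbf{Step Five: the cancellation.}
On $U$ we have $Q=R_2+\frac12\Lie_Yh$. By \eqref{better}, the second term contributes $\lesssim\kappa_ik^{-2+3a}$. By \eqref{hess} and \eqref{hbounds}, $|h_i-\nabla^2u|\lesssim1$ on the support of $\chi_i$. Also $|\nabla u|\lesssim1$ and $\Delta u=8$. Integration by parts gives
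\begin{equation}\label{parts}
 |\langle R_2,\chi_ih_i\rangle|\lesssim|\langle\mathcal BR_2,\chi_i\nabla u\rangle|+\int(\chi_i+|\nabla\chi_i|)|R_2| .
\end{equation}
The Bianchi identity for $g$ says that $\mathcal BR_2=(\mathcal B_{\bar g}-\mathcal B_g)\Ric(g)$. We integrate by parts once more, to take the derivative off $\Ric(g)$. By \eqref{better}, the first term in \eqref{parts} is then $\lesssim k^{-2+3a}\int_{\operatorname{supp}\chi_i}\rho^{-2}$. The same bound holds for $\int\chi_i|R_2|$. The integral of $\rho^{-2}$ is $\lesssim1$ for $i=1$ and $\lesssim k^{-1/2}$ for $i=2$, so these terms are negligible. So is $\int|\nabla\chi_1||R_2|\lesssim k^{-2}$.

For the term with $\nabla\chi_2$, consider the annulus $k^{-3/4}\le d\le k^{-1/4}$ around a pole. There $\bar g$ is flat up to a relative error $O(k^{-1/4})$, and $h$ is circle-invariant. Its frame components are $\lesssim k^{-1+a}$, and the equation gives $|\Delta_xh|\lesssim k^{-5/4+a}d^{-2}$ in the local $C^\alpha$ norm. Subtract a Newtonian potential and expand the remaining harmonic function in spherical harmonics. This gives $d|\nabla h|+d^2|\nabla^2h|\lesssim k^{-5/4+a}$ where $d\approx k^{-1/2}$. Hence $|R_2|\lesssim k^{-9/4+2a}d^{-2}$ there, and $\int|\nabla\chi_2||R_2|\lesssim k^{-9/4+2a}$ is negligible.
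\end{proof}

\section{The second expander}
\begin{thm}\label{second}
For large even $n$, the metric $g_C$ of Theorem \ref{two} is the asymptotic cone of a complete expander $M_2$ on a plane bundle over $\mathbb{RP}^2$.
\end{thm}

Take $\lambda=-1$, and put $\mu=|z|^2/2$ and $s=\mu-k$. Let $\vartheta$ be the unit Hopf one-form on $\Sp^3/\mathbb Z_n$. The K\"ahler expander of \cite{FIK} on $\mathcal O(-n)$ with flat asymptotic cone is
\[
 g_F=\frac{d\mu^2}\phi+\phi\,\vartheta^2+\frac\mu2g_{\Sp^2},\qquad \phi=2\mu-\frac{2k^2}\mu e^{-s},\qquad X_F=\nabla f,\qquad f=-s,\qquad s\ge0 .
\]
Replacing $\phi$ by $2\mu$ gives $(g_e,-z)$. The involution $\sigma$ acts freely on $\mathcal O(-n)$, and $M_2$ will be the quotient. All tensors in this section are invariant under $\sigma$ and the circle.

We multiply all metrics by $2k$, and divide vector fields and $\lambda$ by $2k$. The fibres of $\mathcal O(-n)$ then converge to the cigar soliton
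\[
 \frac{ds^2}{1-e^{-s}}+(1-e^{-s})d\theta^2,\qquad\theta\in\R/4\pi\mathbb Z,\qquad f=-s,
\]
which has curvature $\frac12e^{-s}$. The base has radius about $n$, and the connection has curvature $O(n^{-1})$. Changing the cone displaces the tips of these cigars, and we must follow this displacement to high order before applying a fixed point theorem.

\begin{proof}[Proof of Theorem \ref{second}]
\textbf{Step One: the cigar.}
Let $L_0$ be the operator $L_f$ of the product of the cigar with $\R^2$, acting on tensors that are constant along $\R^2$. Let $\Delta_f=\Delta-\nabla_{\nabla f}$. On the trace of the cigar block, $L_0$ is $\Delta_f+e^{-s}$, which annihilates the positive function $e^{-s}\in L^2(e^{-f})$. On all other components the curvature term is non-positive. Moreover $\Delta_fe^{-cs}\le-c(1-c)e^{-cs}$ for $c\in(0,1)$. Hence $L_0$ has a spectral gap in $L^2(e^{-f})$, and its kernel is spanned by $\Ric$. By these barriers, if $S=O(e^{-cs})$ with $c\in(\frac12,1)$ and $S$ is orthogonal to $\Ric$, then $L_0^{-1}S=O(e^{-cs})$.

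\textbf{Step Two: a first approximation.}
Call a tensor \textit{inner of size $\delta$} if it is $O(\delta e^{-cs})$ for every $c<1$. We require the same of all its covariant derivatives and all its Lie derivatives along the $SU(2)$ action. Horizontal derivatives of such a tensor are inner of size $\delta/n$. So, on such tensors, $L_f$ agrees with the fibrewise operator $L_0$ up to an inner term of size $\delta/n$.

Lemma \ref{flat}, the contraction principle (with $Q$ cut off near the origin) and Remark \ref{reg} give an expander $(g_e+H,-z+Y)$ on $\{|z|\ge2\}$ which is asymptotic to $g_C$. Before rescaling, it satisfies
\begin{equation}\label{outer}
 |z|^l|\partial^lH|+|z|^{l-1}|\partial^lY|=O(n^{-3/2}).
\end{equation}
Let $\chi(s)$ vanish for $s\le1$ and equal $1$ for $s\ge2$. We consider pairs
\[
 g_1=g_F+\chi H+h,\qquad X_1=X_F+\chi Y+y,
\]
where $(H,Y)$ is such an exact solution and $h,y$ are inner of size $n^{-3/2}$. We can write
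\[
 E(g_1,X_1)=E(g_1,X_1)-\chi E(g_e+H,-z+Y).
\]
On the right, all dependence on $(H,Y)$ carries an exponentially decaying factor, because $g_F-g_e$ does. So the error is inner of size $n^{-3/2}$.

\textbf{Step Three: improving the approximation.}
Suppose the error $S$ is inner of size $\delta\le n^{-3/2}$. We show how to reduce its size to $\delta/n$. Let $\zeta$ be a function on $\Sp^2$ which is $O(\delta)$ with all derivatives. Pull back the exact outer solution by the map $z\mapsto(1+\zeta)z$, cut off between $\mu=2k$ and $\mu=3k$. This preserves \eqref{outer} and the asymptotic cone.

The map commutes with dilations for $\mu\le2k$. There it changes $Y$ by $O(\delta/n)$, and it changes $H$ by $2\zeta g_e+d\zeta\otimes z^\flat+z^\flat\otimes d\zeta+O(\delta/n)$. Up to an inner term of size $\delta/n$, the error therefore changes by
\[
 S_\zeta=DE\big(\chi\,(2\zeta g_{\rm cyl}+g_{\rm mix}),0\big).
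\]
Here $DE$ is the linearisation on the product of the cigar with $\R^2$, $g_{\rm cyl}$ is the flat limit of this product, and $g_{\rm mix}$ is a constant tensor with one index in each factor. The coefficients are frozen on each fibre.

We pair $S_\zeta$ with $\Ric$ in $L^2(e^{-f})$. The term $g_{\rm mix}$ contributes nothing, since it is odd under $-1$ on $\R^2$. An exponentially decaying variation also contributes nothing, since $L_0\Ric=0$ and $\dv(e^{-f}\Ric)=0$. So we may replace $\chi g_{\rm cyl}$ by the product metric $g$ itself, for which
\[
 DE(2\zeta g,0)=2\zeta\nabla^2f=-2\zeta\Ric .
\]
Thus there is a unique $\zeta$ for which $S+S_\zeta$ is orthogonal to $\Ric$ on every fibre, and it has size $\delta$. By Step One, $h'=2L_0^{-1}(S+S_\zeta)$ is inner of size $\delta$. Adding $(h',-\mathcal Bh')$ to $(h,y)$ leaves an inner error of size $\delta/n$.

For any fixed $N$, finitely many repetitions give $(g_1,X_1)$ with an inner error of size $n^{-N}$.

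\textbf{Step Four: the exact solution.}
On $g_F$, put
\[
 q_f(h)=-\int\langle L_fh,h\rangle e^{-f},\qquad \|h\|_{\mathcal H}^2=\int\big(|\nabla h|^2+(1+|\nabla f|^2)|h|^2\big)e^{-f}.
\]
Conjugation by $e^{f/2}$ gives $\int|\nabla h|^2e^{-f}\ge\int(\frac14|\nabla f|^2-\frac12\Delta f)|h|^2e^{-f}$. By the formula for $\phi$, this potential is at least $c(1+|\nabla f|^2)$. So $\int|\nabla h|^2e^{-f}\ge c\|h\|_{\mathcal H}^2$, with $c>0$ independent of $n$.

The operator $L_f$ preserves the splitting into Hermitian and anti-Hermitian tensors. On anti-Hermitian tensors, the curvature term is non-positive up to $O(n^{-1})$, as in Step One. On Hermitian tensors, viewed as two-forms, $-L_f$ is the weighted Hodge Laplacian plus $-2\lambda=k^{-1}$ (cf.\ \cite{HM}). Since the curvature is bounded, it follows that
\[
 q_f(h)\ge cn^{-1}\|h\|_{\mathcal H}^2 .
\]

Let $P$ be the operator in \eqref{expand} for $(g_1,X_1)$. The bilinear form of $2P$ differs from that of $-L_f$ by $O(n^{-3/2})$ on $\mathcal H$. So $P$ is invertible by the Lax--Milgram theorem. Now apply Schauder estimates on balls of radius $(n+s)^{-1}$. If $S$ is bounded by $e^{-3s/4}$ in $C^\alpha$, then $P^{-1}S$ is $O(n^{C}e^{-2s/5})$ in $C^{2,\alpha}$, where the exponent $C$ does not depend on $N$. Quadratic terms decay like $e^{-4s/5}$. For $N>2C$, the contraction principle therefore gives an exact expander. It differs from the outer solution by exponentially decaying terms, so it is asymptotic to $g_C$.
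\end{proof}

\section{Non-uniqueness}
\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{two} and \ref{second} provide the three solitons. A complete shrinker with bounded curvature is gradient \cite{Nab}. By \eqref{AC}, its potential blows down to a positive function with Hessian $\lambda g_C$, so $g_C$ is a Riemannian cone. The scalar curvature $R$ of a complete shrinker is non-negative \cite{Chen}, and hence so is that of $g_C$.

On either expander, $v=\max\{-R,0\}$ is therefore $O(|z|^{-4})$. We have $\Delta R-\nabla_XR=2\lambda R-2|\Ric|^2$ and $\dv X=4\lambda-R$. Multiplying the first identity by $v$ and integrating gives
\[
 \int|\nabla v|^2=\int v\big(\tfrac12R^2-2|\Ric|^2\big)\le0 .
\]
So $R\ge0$ on all three solitons. If $R$ vanished somewhere, the strong maximum principle would make the soliton Ricci-flat. A complete manifold with a non-isometric homothety is Euclidean, which our manifolds are not. Thus $R>0$.
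\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
For $\lambda t<0$, let $g(t)=-2\lambda t\,\psi_t^*g$, where $\psi_t$ is generated by $X/(-2\lambda t)$. This is a Ricci flow with $|\Rm|\le C/|t|$. By \eqref{AC}, the maps $\sqrt{-2\lambda t}\,\psi_t$ converge smoothly on the end as $t\to0$. In the limiting coordinates, $g(t)$ converges smoothly to $g_C$ away from the vertex. The part of the manifold outside $\{|z|>\epsilon\}$ has diameter $O(\epsilon+\sqrt{|t|})$, which gives Gromov--Hausdorff convergence. The flows of $M_1$ and $M_2$ thus both continue the flow of $M_0$. Their Euler characteristics are $\frac n2+1$ and $1$.
\end{proof}

Like those of \cite{AK}, our flows are non-compact. Stolarski \cite{Sto} has shown that every asymptotically conical shrinker models a singularity of a Ricci flow on a closed manifold, but we have not transplanted the two continuations to that setting. We also do not claim that the expanders are gradient. Finally, $M_0$ contains a Schwarzschild region and is presumably unstable, so uniqueness may still hold for generic four-dimensional flows.

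\appendix
\section{The instantons revisited}
\begin{proof}[Proof of Lemma \ref{model}]
At infinity, $L$ acts on frame components as the scalar Laplacian, up to decaying terms. By the usual weighted theory on such ends (cf.\ \cite{Min,Fos}), it is Fredholm of index zero for $a\in(0,1)$. Each element of its kernel equals a constant tensor times $|x|^{-1}$, up to $O(|x|^{-2+\epsilon})$. The trace and divergence of such an element are harmonic and decay, so they vanish. The space $\R^3\times\Sp^1$ has no kernel.

\textbf{The hyperk\"ahler cases.}
Write an element of the kernel as $\sum\omega_l\circ F_l$. Each $d^*F_l$ is harmonic and decays, so $F_l$ is closed. This forces its $|x|^{-1}$ term to vanish, so $F_l\in L^2$. By \cite{Hit}, $F_l$ is invariant under the rotation group. The kernel is therefore a sum of copies of the three-dimensional representation spanned by the $\omega_l$. It has no vector fixed by $D_2\subset D_k$, which gives a bound independent of $k$. Taub--NUT has a one-dimensional space of $L^2$ harmonic forms \cite{Hit}, so a rotation by $\pi$ fixes a one-dimensional part of its kernel.

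\textbf{The Schwarzschild case.}
Decompose tensors invariant under the circle and $\sigma$ into $SO(3)$ representations of spin $l$. Spins $1$ and $3$ contain no $D_k$-invariant vectors. It suffices to show that no other spin occurs in the kernel.

For $l=0$, an element $h$ of the kernel is a rotationally symmetric Ricci-flat deformation. By Birkhoff's theorem, it is a change of the mass $M$ plus $\Lie_Zg$, with $Z$ smooth and radial. The circle at infinity has length $8\pi M$, so decay excludes a change of mass. Then $\dv Z=0$, which forces $Z=0$.

For the other spins, let $r$ be the radius of the spheres and $y=\sqrt{1-2M/r}$. We show that, on each sphere, the integral of the tangential part of $|\nabla h|^2$ is at least that of $2\langle\Rm h,h\rangle$. An element of the kernel is then radially parallel, and so vanishes. The radial plane and the spheres have sectional curvature $(1-y^2)/r^2$, and the mixed planes have $-(1-y^2)/2r^2$. Hence $2r^2\langle\Rm h,h\rangle\le4(1-y^2)|h|^2$.

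The tangential derivative is $r^{-1}(D+yJ)$, where $D$ is the connection of the unit sphere and $J$ is algebraic. We have $\int|Dh|^2\ge(l(l+1)-4)\int|h|^2$ and $|Jh|^2\le6|h|^2$. Since $\sqrt6\,y+2\sqrt{1-y^2}\le\sqrt{10}$, this settles $l\ge4$.

Let $l=2$, and let $\mathcal Y$ be a spherical harmonic of degree two. Write $e_0$ and $e_r$ for the circle and radial directions. By $\sigma$-invariance, the components of $h$ with exactly one index $e_0$ reduce to a co-exact one-form on the sphere. For these, the required inequality reads $5+y^2\ge1-y^2$. The remaining components have the form
\[
 h_{00}=-(c+t)\mathcal Y,\qquad h_{rr}=(t-c)\mathcal Y,\qquad h_{r\cdot}=U\,d\mathcal Y,\qquad h|_{T\Sp^2}=c\mathcal Yg_{\Sp^2}+Z(D^2\mathcal Y+3\mathcal Yg_{\Sp^2}).
\]
Up to a positive factor, the tangential energy minus the curvature term is
\begin{align*}
 &(c+t)^2+(t-c-2yU)^2+\tfrac23\big(y(t-2c)-3U\big)^2+2(c+yU)^2+4(U-yZ)^2+4(yU-Z)^2\\
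 &\qquad-(1-y^2)\big(\tfrac83c^2-\tfrac23t^2+2U^2-4Z^2\big).
\end{align*}
Minimising over $Z$ and $U$ leaves
\[
 \tfrac43(1+2y^2)c^2+\tfrac23(4-y^2)t^2-\frac{2y^2(4-y^2)}{3(2+y^2)}(t-2c)^2 .
\]
This is non-negative by the Cauchy--Schwarz inequality, because $(2+y^2)(1+2y^2)-9y^2=2(1-y^2)^2\ge0$.
\end{proof}

\end{document}
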